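# Absolute purity, finiteness and duality for motivic spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Déglise's absolute purity conjecture for the motivic sphere spectrum on excellent regular schemes, after inverting the residue characteristics. We also prove finiteness of the six operations on quasi-excellent schemes, and Grothendieck–Verdier duality, for motivic spectra localized at a prime invertible on the base. These are the motivic forms of Gabber's three theorems on étale sheaves. They apply to Voevodsky motives, K-motives and algebraic cobordism.

## 1. Introduction

Garkusha and Panin [GP] constructed K-motives over a perfect field, modelled on Voevodsky's motives, as a framework for the motivic spectral sequence. Over a general base $X$, the natural extensions of these theories are the modules in $\mathrm{SH}(X)$ over effective K-theory $\mathrm{kgl}$ and over motivic cohomology $H\mathbb Z$. For Voevodsky's motives this identification is a recent theorem of Zhang [Z].

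Since Beilinson, the aim has been for such categories to behave on arithmetic schemes as étale sheaves do. The six operations exist [Ay, CD1]. The missing parts are absolute purity, finiteness and duality, which Gabber proved for étale sheaves [ILO]. We prove all three for $\mathrm{SH}$ itself, with the same restriction on coefficients as in the étale theory.

All schemes are separated, noetherian and of finite dimension.

**Theorem A (absolute purity).** *Let $i:Z\to X$ be a closed immersion of excellent regular schemes, with normal bundle $\mathcal N$. Let $\Lambda\subset\mathbb Q$ be a subring in which every positive residue characteristic of $Z$ is invertible. Then the purity map*
$$\Sigma^{-\mathcal N}\mathbf 1_Z\longrightarrow i^!\mathbf 1_X$$
*is an equivalence in $\mathrm{SH}(Z)_\Lambda$.*

Over $\mathbb Z_p$, for example, one inverts only $p$, however ramified $X$ and $Z$ may be.

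**Theorem B (finiteness).** *Let $\ell$ be a prime. On quasi-excellent $\mathbb Z[1/\ell]$-schemes, all six operations, for morphisms of finite type, preserve the compact objects of $\mathrm{SH}(-)_{(\ell)}$.*

**Theorem C (duality).** *Let $f:X\to S$ be of finite type, where $S$ is an excellent regular $\mathbb Z[1/\ell]$-scheme. Put $D_X=\underline{\mathrm{Hom}}(-,f^!\mathbf 1)$. Then $F\to D_XD_XF$ is an equivalence for every compact $F\in\mathrm{SH}(X)_{(\ell)}$.*

**Corollary D.** *Over $\mathbb Z[1/\ell]$, the three theorems hold for modules over $H\mathbb Z_{(\ell)}$, $\mathrm{kgl}_{(\ell)}$ and $\mathrm{MGL}_{(\ell)}$.*

**Corollary E.** *Let $X$ be regular and quasi-projective over $\mathbb Z$, with $X[1/N]$ smooth over $\mathbb Z[1/N]$. Then*
$$H\mathbb Z^{2n-m,n}(X)[1/N]\cong \mathrm{CH}^n(X,m)[1/N].$$
*In particular $\mathrm{CH}^*(X)[1/N]$ is a graded commutative ring.*

### Previous results

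Déglise [De] conjectured that Theorem A holds with $\Lambda=\mathbb Z$ for all regular schemes; see also [DJK, §4.3]. The principal known cases of absolute purity are:

- smooth pairs (Morel–Voevodsky), and hence regular schemes over a field [DFJK];
- periodic K-theory and rational motives [CD1], and the rational sphere [DFJK];
- étale motives [CD2];
- closed points of Dedekind schemes, for $H\mathbb Z$ [Sp] and related spectra [Rö].

The preprint [L] studies the mod $p$ comparison with Borel–Moore homology along a normal crossings special fibre in characteristic $p$.

Finiteness and duality for $\mathrm{SH}$ were known for varieties over a field with the characteristic inverted [Ay, BD, EK]. In mixed characteristic they were known with rational coefficients [CD1, DFJK]. The rational intersection product on regular schemes is due to Gillet–Soulé [GS]. To my knowledge, Theorems A–C were open in mixed characteristic even for $H\mathbb Z/\ell$.

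I do not prove the $p$-primary part of the conjecture in residue characteristic $p$ in general. Proposition 8.1 proves it for odd $p$ on a class that includes all strictly semistable schemes.

### Method

Gabber's second proof of étale purity [ILO, XVI] descends purity along an alteration by a trace. This fails for the sphere, because the trace carries a nontrivial Thom twist. We therefore reverse the usual order and prove finiteness before purity.

We first prove purity for discrete valuation rings and for monomial models (§§3–4). This suffices for finiteness over $\mathbb Z_{(p)}$ (§5), so the obstruction to purity is compact. Gabber's trace argument kills its motive, and Bachmann's conservativity theorem then kills the obstruction (§6). General finiteness and duality follow by iterating local uniformization and applying a nilpotence lemma (§§5 and 7).

The use of local uniformization follows Gabber [ILO, XIII] and [CD1, §4.2]. The isolation of a local obstruction in Lemma 4.1 is a device from Deligne's *Théorèmes de finitude* in SGA 4½.

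## 2. Preliminaries

Fix a prime $\ell$ and put $\mathcal D(X)=\mathrm{SH}(X)_{(\ell)}$. Thick subcategories are always assumed closed under the suspensions $\Sigma^{a,b}$. An object is *cellular* if it lies in the localizing subcategory generated by the $\Sigma^{a,b}\mathbf 1$.

Let $H$ be the $\ell$-localization of Spitzweck's $H\mathbb Z$. It is an oriented commutative ring spectrum, stable under base change. Over $\mathbb Z[1/\ell]$ it is cellular, by the Hopkins–Morel–Hoyois theorem [Ho1, Sp].

### 2.1. Six operations

Besides localization and base change, we use the following standard facts [Ay, CD1].

**(S1)** The functors $f_*$ and $f^!$ preserve colimits. The operations $f^*$, $f_!$ and $\otimes$ preserve compact objects. The compact objects form the thick subcategory generated by the $h_*\mathbf 1$ with $h$ proper. Compactness is Zariski local.

**(S2)** If $X=\lim X_\alpha$ with affine transition maps and projections $\rho_\alpha$, then $\mathcal D(X)^\omega=\operatorname{colim}\mathcal D(X_\alpha)^\omega$. Testing on compact objects gives
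$$i^!E\simeq\operatorname{colim}\rho_\alpha^*i_\alpha^!E$$
for a cartesian system of closed immersions $i_\alpha$ with limit $i$, and $E$ defined at a finite stage.

**(S3)** For $x\in X$, let $x^*$ and $x^!$ denote restriction to $\operatorname{Spec}\mathcal O_{X,x}$ followed by $*$- or $!$-restriction to the closed point. Each of these two families is conservative. Indeed, at a point of minimal height where $E$ has nonzero localization, that localization is supported at the closed point.

For a quasi-projective local complete intersection morphism $f$ with cotangent complex $L_f$, Déglise–Jin–Khan [DJK] construct a purity transformation $\mathfrak p_f:\Sigma^{L_f}f^*\to f^!$. It is multiplication by a fundamental class. Put
$$c_f(E)=\operatorname{cofib}\mathfrak p_f(E).$$
The transformation is compatible with composition and with Tor-independent base change. This gives (P1)–(P3) below; (P4) is from [DFJK].

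**(P1)** We have $c_f=0$ for smooth $f$, and there are cofibre sequences
$$c_g(\Sigma^{L_f}f^*E)\to c_{fg}(E)\to g^!c_f(E).$$
In particular, $c_i(E)=0$ if $i$ is a closed immersion of smooth $B$-schemes and $E$ comes from $B$.

**(P2)** Let $f'$ be a Tor-independent base change of $f$ along $g$, and let $g'$ be the base change of $g$. If $g$ is proper, then $c_f(g_*E)\simeq g'_*c_{f'}(E)$. If $g$ is smooth, or a cofiltered limit of smooth affine morphisms, then $g'^*c_f(E)\simeq c_{f'}(g^*E)$.

**(P3)** The functor $c_f$ preserves colimits. If $A$ is invertible or cellular, then $c_f(E\otimes A)\simeq c_f(E)\otimes f^*A$.

**(P4)** If the source and target of $f$ are regular, then $c_f(\mathbf 1)\otimes\mathbb Q=0$. If they also lie over a field, then $c_f(\mathbf 1)=0$.

### 2.2. Fields

Over a field $k$, the homotopy sheaves of a motivic spectrum or motivic $S^1$-spectrum are strictly $\mathbb A^1$-invariant. They inject into their values on function fields [Mo1; Ho1, §2]. Consequently:

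- vanishing and connectivity can be tested on the infinite, finitely generated, separable extensions of $k$;
- pullback to a purely transcendental extension is conservative;
- $\Omega_{\mathbb G_m}$ preserves connectivity.

Let $\eta$ denote the Hopf map.

**Lemma 2.1.** *Let $k$ have characteristic $p>0$, and let $E\in\mathcal D(k)$.*

1. *If $E$ is bounded below and $H\otimes E=0$, then $\eta$ acts invertibly on $E$.*
2. *If $\ell$ is odd and $\eta$ acts invertibly on $E$, then $E=0$.*
3. *If $k$ is finitely generated, $\ell\ne p$, $E$ is compact and $H\otimes E=0$, then $E=0$.*

*Proof.* (1) Suppose $E/\eta\neq0$, and let $M$ be its lowest nonzero homotopy module. Since $\underline\pi_0H=\underline\pi_0(\mathbf 1)/\eta$, the vanishing of $H\otimes E/\eta$ gives $M=\eta M$. But $M$ is an extension of two modules killed by $\eta$, so $\eta^2M=0$. Hence $M=0$, a contradiction.

(2) Over $\mathbb F_p$, the endomorphism ring of the $\eta$-inverted sphere is the Witt ring $W(\mathbb F_p)$ [Mo2]. This ring is killed by $4$.

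(3) With $p$ inverted, $\mathrm{SH}$ is invariant under purely inseparable extensions [EK]. So we may pass to the perfection of $k$, which has finite cohomological dimension. Over such a field, Bachmann's theorem [Ba1] says that an object of $\mathrm{SH}(k)[1/p]$ with zero motive vanishes, provided it is bounded below and effective up to a twist. Compact objects of $\mathcal D(k)$ have both properties. ∎

### 2.3. Pure local rings

For a regular local ring $R$ with closed point $i$, put $C(R)=c_i(\mathbf 1)$. Call $R$ *pure* if $C(R)=0$. Call a scheme *pure* if it is regular and all its local rings are pure. Regular local rings containing a field are pure by (P4).

**Lemma 2.2.** *Let $f:X\to Y$ be a quasi-projective morphism of regular schemes. Let $x\in X$, and suppose that $\mathcal O_{Y,f(x)}$ is pure. Then $\mathcal O_{X,x}$ is pure if and only if $x^!c_f(\mathbf 1)=0$.*

*In particular, if $Y$ is pure, then $X$ is pure if and only if $c_f(\mathbf 1)=0$.*

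*Proof.* Localize $Y$ at $y=f(x)$. Shrink $X$ so that the closure $i:W\to X$ of $x$ is regular. Apply (P1) to $W\to y\to Y$. By (P4) and the hypothesis, $c_{fi}(\mathbf 1)=0$.

Now (P1) for $W\to X\to Y$ identifies $i^!c_f(\mathbf 1)$ with an invertible twist of $c_i(\mathbf 1)$. Restrict to the generic point of $W$. The last assertion follows from (S3). ∎

Thus purity of local rings ascends along smooth morphisms. It also descends in the following case.

**Lemma 2.3.** *Let $y$ be a point of a regular scheme $Y$. Let $\xi$ be the generic point of $y\times\mathbb G_m^r$ in $Y\times\mathbb G_m^r$. If $\mathcal O_\xi$ is pure, so is $\mathcal O_y$.*

*Proof.* By (P2), $C(\mathcal O_\xi)$ is the pullback of $C(\mathcal O_y)$ to a purely transcendental extension. ∎

## 3. Discrete valuation rings

This case follows by combining known results.

**Proposition 3.1.** *A discrete valuation ring $V$ of mixed characteristic $(0,p)$, with $p\ne\ell$, is pure.*

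*Proof.* Let $\pi$ be a uniformizer, $k$ the residue field and $i$ the closed point. Put $C=C(V)$.

Every infinite, finitely generated, separable extension $k'/k$ is the residue field of a henselian discrete valuation ring $V'$ that is ind-smooth over $V$ and has uniformizer $\pi$. Put $K'=V'[1/\pi]$. By (P2) and §2.2, we may test vanishing and connectivity on these rings.

*Step 1: $C$ is bounded below.* Let $F_m$ be the motivic $S^1$-suspension spectrum of $\mathbb G_m^{\wedge m}$ over $V$. Motivic localization preserves connectivity over a field [Mo1]. It lowers connectivity by at most one over a Dedekind scheme with infinite residue fields [SS]. Hence
$$(i^!F_m)(k')=\operatorname{fib}\big(F_m(V')\to F_m(K')\big)$$
is $(-1)$-connective, and so $i^!F_m$ is $(-1)$-connective.

The $S^1$-spectra underlying $i^!\mathbf 1$ are the $\ell$-localizations of $\operatorname{colim}_m\Omega^m_{\mathbb G_m}i^!F_{m+b}$, for $b\in\mathbb Z$. They are $(-1)$-connective by §2.2. So $i^!\mathbf 1$, and hence $C$, is bounded below.

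*Step 2: a criterion.* Let $E\in\mathcal D(V)$. Suppose that for every $V'$ as above,
$$E^{a,b}(V')\xrightarrow{\ \sim\ }E^{a,b}(k'),\qquad (1,[\pi]):E^{a,b}(V')\oplus E^{a-1,b-1}(V')\xrightarrow{\ \sim\ }E^{a,b}(K'). \tag{3.1}$$
We claim that $c_i(E)=0$.

The stable cohomotopy of $\mathbb A^1_{\mathbb Z}$ with support at the origin is free of rank one over that of $\mathbb Z$. Both the fundamental class and the boundary $\partial[t]$ are generators. Pull back along $t\mapsto\pi$. We find that the fundamental class of the closed point of $V'$ is $\partial[\pi]$, up to a unit.

By (3.1) and the localization sequence, $e\mapsto\partial([\pi]e)$ is a bijection
$$E^{a-2,b-1}(V')\to E^{a,b}_{k'}(V').$$
Up to a unit, it is restriction to $k'$ followed by the purity map. So the purity map is bijective over each $k'$, which proves the claim.

*Step 3: $\eta$ acts invertibly on $C$.* For $A=V'$, $K'$ or $k'$, the group $(H/\ell)^{a,b}(A)$ is $H^a_{\text{ét}}(A,\mu_\ell^{\otimes b})$ if $a\le b$, and is zero otherwise. This identification is natural and multiplicative [Sp; BEM, Theorem 1.1]. The Galois cohomology of a henselian discretely valued field now gives (3.1) for $H/\ell$.

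By (P3), $H\otimes C/\ell=c_i(H/\ell)=0$. Step 1 and Lemma 2.1(1) give $(C/\eta)/\ell=0$. Also $C\otimes\mathbb Q=0$ by (P4). Hence $C/\eta=0$.

*Step 4.* If $\ell$ is odd, Lemma 2.1(2) finishes the proof. Let $\ell=2$. By Step 3, $C=c_i(\mathbf 1[\eta^{-1}])$. Over Dedekind schemes and fields containing $1/2$, Bachmann [Ba2] constructs a fibre sequence
$$\mathbf 1[\eta^{-1}]_{(2)}\to \mathrm{kw}_{(2)}\to\Sigma^4\mathrm{kw}_{(2)}.$$
He shows that $\mathrm{kw}$ is stable under base change among these schemes, and that its homotopy sheaves are $\underline W[\eta^{\pm1},\beta]$, with $\beta$ of degree $4$.

We have $\eta[\pi]=\langle\pi\rangle-1$. So (3.1) for $\mathrm{kw}_{(2)}$ follows from Springer's theorem:
$$W(V')=W(k'),\qquad W(K')=W(V')\oplus\langle\pi\rangle W(V').$$
Thus $c_i(\mathrm{kw}_{(2)})=0$, and $C=0$. ∎

## 4. Monomial schemes

Keep $V,\pi,k,p$ as in §3. Call a regular flat $V$-scheme $Y$ of finite type *monomial* if the following hold. Its reduced special fibre is a strict normal crossings divisor. Étale locally along that fibre, $Y$ is étale over
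$$\operatorname{Spec}V[z_1,\dots,z_n]/(z_1^{c_1}\cdots z_n^{c_n}-\pi), \tag{4.1}$$
where the $c_j\ge0$ are not all divisible by $p$.

Since $\mathcal D$ does not satisfy étale descent, we cannot check purity in these charts. We use different ones. For $a=(a_1,\dots,a_r)$ with all $a_j>0$, put
$$M_a=\operatorname{Spec}V[u^{\pm1},t_1,\dots,t_r]/(ut^a-\pi),\qquad t^a=t_1^{a_1}\cdots t_r^{a_r}.$$
This scheme is regular.

**Lemma 4.1.** *$M_a$ is pure.*

*Proof.* We use induction on $r$.

Let $r=1$ and $a=(d)$. The reduced special fibre is $\mathbb G_{m,k}$. The local ring at its generic point is pure by Proposition 3.1, so it remains to treat its closed points $y$. The action
$$M_a\times\mathbb G_m\to M_a,\qquad (u,t,\lambda)\mapsto(\lambda^{-d}u,\lambda t)$$
is smooth. It sends the generic point $\xi$ of $y\times\mathbb G_m$ to the generic point of the special fibre. So $\mathcal O_\xi$ is pure by Lemma 2.2, and $\mathcal O_y$ is pure by Lemma 2.3.

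Let $r\ge2$. Write $a=da'$ with $\gcd(a')=1$. Put $B=M_{(d)}$, with coordinates $u,s$. Both $B$ and the divisor $\iota:B_0=\{s=0\}\to B$ are pure. Consider
$$m:\mathbb A^r_B\to\mathbb A^1_B,\quad t\mapsto t^{a'},$$
and the section $\sigma:B\to\mathbb A^1_B$ given by $s$. The base change of $\sigma$ along $m$ is a regular immersion $\nu:M_a\to\mathbb A^r_B$. By Lemma 2.2, it suffices to show that $c_\nu(\mathbf 1)=0$.

Where some $t_j$ is invertible, we can absorb $t_j^{a_j}$ into $u$ and apply the induction hypothesis. So $c_\nu(\mathbf 1)$ is the pushforward of an object $C_0$ on $\{t=0\}\cong B_0$.

Let $\gamma:\mathbb A^r_B\to\mathbb P^r\times\mathbb A^1_B$ be the graph of $m$. Let $\bar\sigma=\mathrm{id}_{\mathbb P^r}\times\sigma$, and put $G=c_{\bar\sigma}(\gamma_!\mathbf 1)\in\mathcal D(\mathbb P^r_B)$. By (P2), $G$ restricts to $\nu_*c_\nu(\mathbf 1)$ on $\mathbb A^r_B$. Hence $G$ is supported on the disjoint union of the origin and the hyperplane at infinity.

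Push forward to $B$ and use (P2) again. We find that $\iota_*C_0$ is a direct summand of $c_\sigma(m_!\mathbf 1)$.

Now stratify $\mathbb A^r$ by its torus orbits. Since $a'$ is primitive, the open orbit is a trivial $\mathbb G_m^{r-1}$-bundle over $\mathbb G_m$ via $m$. The other orbits are split tori mapping to the zero section $z:B\to\mathbb A^1_B$. So $m_!\mathbf 1$ lies in the thick subcategory generated by $\mathbf 1$ and $z_*\mathbf 1$. We have
$$c_\sigma(\mathbf 1)=0,\qquad c_\sigma(z_*\mathbf 1)=\iota_*c_\iota(\mathbf 1)=0,$$
by (P1), (P2) and Lemma 2.2. Therefore $C_0=0$. ∎

**Proposition 4.2.** *Monomial schemes are pure.*

*Proof.* Let $y$ be a point of the special fibre of a monomial scheme $Y$. Near $y$, write $\pi=ut^a$, where $u$ is a unit and $t_1,\dots,t_r$ define the components of the special fibre through $y$. The stratum $Y_0=\{t=0\}$ is smooth over $k$. Define
$$\Phi:Y\times\mathbb G_m^r\to M_a$$
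by the functions $u\lambda^{-a},\lambda_1t_1,\dots,\lambda_rt_r$.

Over $\{t=0\}$, this is the map $u\lambda^{-a}:Y_0\times\mathbb G_m^r\to\mathbb G_{m,k}$. We claim that its logarithmic differential
$$d\log u-\sum a_j\,d\log\lambda_j$$
is nowhere zero along $y\times\mathbb G_m^r$.

This is clear if some $a_j$ is prime to $p$. Otherwise, changing the equations $t_j$ multiplies $u$ by a $p$-th power, so we may compute $d\log u$ in a chart (4.1). There it equals $\sum c_j\,d\log z_j$, summed over the coordinates invertible at $y$. One of these $c_j$ is prime to $p$, which proves the claim.

The coordinates $t_j$ on $M_a$ form a regular sequence, and so do their pullbacks. By the local criterion of flatness, $\Phi$ is smooth along $y\times\mathbb G_m^r$. Lemmas 4.1, 2.2 and 2.3 now show that $\mathcal O_y$ is pure. ∎

For a prime $q$, a *$q'$-alteration* is a proper, surjective, generically finite morphism of integral schemes whose degree is prime to $q$. We use two theorems of Gabber. In both, $X$ is integral and $Z\subsetneq X$ is closed.

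**(G1)** [ILO, Introduction, Theorem 2, and II.3.2.1]. *Suppose $X$ is quasi-excellent and $q$ is invertible on $X$. There exist a $q'$-alteration $Y\to X$, a finite Nisnevich cover $\{Y_\alpha\to Y\}$ and $X$-morphisms $Y_\alpha\to X_\alpha$. Here $X_\alpha$ is regular and of finite type over $X$, and the preimage of $Z$ in $X_\alpha$ is the support of a strict normal crossings divisor.*

**(G2)** [ILO, Introduction, Theorem 3(2)]. *Suppose $X$ is flat and of finite type over $\mathbb Z_{(p)}$, and $q\ne p$. There is a projective $q'$-alteration $Y\to X$, with $Y$ regular and defined over the normalization $S'$ of $\mathbb Z_{(p)}$ in a number field. There is a normal crossings divisor $D\subset Y$ containing the special fibre, such that the preimage of $Z$ is a union of components of $D$. Étale locally along the special fibre, $Y$ has the form (4.1) over a local ring of $S'$, and $D$ is a union of coordinate divisors.*

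In (G2) we may make $D$ strict by blowing up its strata. In the charts this changes the exponent vector by a matrix in $\mathrm{GL}_n(\mathbb Z)$, so the other properties persist. Then $Y$ and every intersection of components of $D$ is monomial or of characteristic $p$. All of them are therefore pure.

Call a quasi-excellent $\mathbb Z[1/\ell]$-scheme $S$ *admissible* if every integral $S$-scheme $X$ of finite type satisfies two conditions:

1. $X$ has a dense pure open subscheme.
2. For all $Z$ and $q$ as in (G1), the data in (G1) can be chosen so that each $X_\alpha$, and each intersection of components of its divisor, is pure.

**Corollary 4.3.** *$\operatorname{Spec}\mathbb Z_{(p)}$ is admissible for $p\ne\ell$.*

*Proof.* Every $X$ has a dense regular open subscheme lying over a field, which gives (1). If $X$ itself lies over a field, (2) follows from (G1) and (P4). Otherwise $X$ is flat and $q\ne p$, and we use (G2) with $X_\alpha=Y_\alpha=Y$. ∎

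## 5. Finiteness over an admissible base

Fix a quasi-excellent $\mathbb Z[1/\ell]$-scheme $S$. In this section all schemes are of finite type over $S$.

We first choose the prime $q$. If $\ell=2$, take $q=2$. If $\ell$ is odd, there is Morel's decomposition $\mathcal D=\mathcal D^+\times\mathcal D^-$, compatible with all the operations, and we treat the factors separately.

- On $\mathcal D^+$, a bilinear form acts through its rank. Take $q=\ell$.
- On $\mathcal D^-$, the hyperbolic plane $\mathsf h$ acts as zero and $\eta$ is invertible. By Lemma 2.1(2), (S3) and localization, $\mathcal D^-(X)=\mathcal D^-(X[1/2])$. Replace $S$ by $S[1/2]$ and take $q=2$.

We continue to write $\mathcal D$ for the factor under consideration.

**Lemma 5.1.** *If $h:Y\to X$ is a $q'$-alteration, then $\mathbf 1\to h_*\mathbf 1$ has a retraction over a dense open subscheme of $X$.*

*Proof.* By (S2) it suffices to treat the extension $L/K$ of function fields. By [EK] we may assume it is separable. For $b\in L^\times$, the composite
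$$\mathbf 1\to h_*\mathbf 1\xrightarrow{\langle b\rangle}h_*\mathbf 1\simeq h_!h^!\mathbf 1\to\mathbf 1$$
is the class of the form $\operatorname{Tr}_{L/K}(bxy)$ [Ho2, Theorem 1.9]. On $\mathcal D^+$ this is the unit $[L:K]$.

In the other cases $[L:K]=2m+1$ is odd. By Scharlau's computation of transfers, $b$ can be chosen so that the form is $1+m\mathsf h$. This equals $1$ on $\mathcal D^-$. For $\ell=2$ it has inverse $1-\frac{m}{2m+1}\mathsf h$, because $\mathsf h^2=2\mathsf h$. ∎

For a point $x$ over $s\in S$, put
$$\delta(x)=\dim\overline{\{s\}}+\operatorname{trdeg}(\kappa(x)/\kappa(s)),\qquad \delta(X)=\max_{x\in X}\delta(x).$$
By the dimension inequality, $\delta$ drops strictly under proper specialization. The number $\delta(X)$ is unchanged by alterations and by passing to dense open subschemes.

Let $\mathcal C_d(X)$ be the thick subcategory generated by the $h_*\mathbf 1_W$, with $h:W\to X$ proper and $\delta(W)\le d$. Then $\mathcal C_{-1}=0$, and $\bigcup_d\mathcal C_d(X)=\mathcal D(X)^\omega$.

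By compactification and localization, $\mathcal C_d(X)$ contains $g_!\mathbf 1_W$ for every $g:W\to X$ with $\delta(W)\le d$. So $\mathcal C_d$ is stable under all $f_!$, and under $f^*$ for quasi-finite $f$.

**Lemma 5.2 (nilpotence).** *Suppose $\mathcal C_e$ is stable under all $f_*$. Call a morphism negligible if it factors through an object of $\mathcal C_e$. If $\delta(X)<n$, then a composite of $n$ morphisms in $\mathcal D(X)$, each negligible on some Nisnevich cover, is negligible.*

*Proof.* The functors in the localization triangles preserve $\mathcal C_e$. They therefore descend to the Verdier quotients $\mathcal D/\mathcal C_e$, where negligible means zero. We work in these quotients.

We show by induction on $k$ that the composite $u:F\to G$ of the first $k$ morphisms vanishes outside a closed subset $T$ with $\delta(T)<n-k$. For $k=0$ take $T=X$.

Let $v$ be the next morphism, and suppose it vanishes on the Nisnevich cover $\epsilon:X'\to X$. A dense open subscheme of $T_{\rm red}$ lifts to $X'$. Remove its complement in $T$ from $X$; this complement has $\delta<n-k-1$.

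Now $i:T_{\rm red}\to X$ lifts to a closed immersion $i'$ into $X'$. Hence $i^!v=i'^!\epsilon^*v=0$. Since $u$ vanishes outside $T$, it factors through $i_*i^!G$. Thus $vu=0$. ∎

**Proposition 5.3.** *If $S$ is admissible, the six operations preserve compact objects on $S$-schemes of finite type.*

*Proof.* We show by induction on $d$ that $\mathcal C_d$ is stable under all $f_*$. This is enough. Indeed, $f^!$ is handled locally by factoring $f$ into a closed immersion and a smooth morphism, and $\underline{\mathrm{Hom}}(g_\sharp\mathbf 1,-)=g_*g^*$ for smooth $g$.

Assume the assertion for $d-1$. We prove the following.

> $(*)$ Let $X$ be integral with $\delta(X)=d$. Let $j:U\to X$ be a dense pure open subscheme, with complement $i:Z\to X$. Then $i^*j_*\mathbf 1\in\mathcal C_{d-1}(Z)$.

Granting $(*)$, let $g$ be any morphism whose source $U$ is integral and pure with $\delta(U)=d$. Compactifying $g$ shows that the cofibre of $g_!\mathbf 1\to g_*\mathbf 1$ lies in $\mathcal C_{d-1}$. By admissibility, the objects $g_!\mathbf 1$ together with $\mathcal C_{d-1}$ generate $\mathcal C_d$. So do the objects $g_*\mathbf 1$ together with $\mathcal C_{d-1}$. This last family is stable under all $f_*$, which completes the induction.

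It remains to prove $(*)$. For an $X$-scheme $Y$, let $i_Y,j_Y$ be the base changes of $i,j$, and put
$$\Psi_Y=i_Y^*j_{Y*}\mathbf 1\in\mathcal D(Z_Y).$$
An $X$-morphism $g:Y'\to Y$ gives a base change map $g^*\Psi_Y\to\Psi_{Y'}$. These maps are transitive, and they are equivalences for étale $g$.

*Step 1: for every $q'$-alteration $h:Y\to X$, the map $\Psi_X\to h_*\Psi_Y$ is split injective modulo $\mathcal C_{d-1}$.*

Choose a dense open $U'\subset U$ over which $\mathbf 1\to h_*\mathbf 1$ has a retraction, and let $j':U'\to X$ be the inclusion. By admissibility there are open subschemes $U'=U_0\subset\dots\subset U_m=U$ such that each $W_k=(U_k\setminus U_{k-1})_{\rm red}$ is pure and has trivial normal bundle in $U_k$.

By Lemma 2.2, the fibre of $j_*\mathbf 1\to j'_*\mathbf 1$ is an iterated extension of suspensions of the objects $(W_k\to X)_*\mathbf 1$. These lie in $\mathcal C_{d-1}$ by induction. So $j_*\mathbf 1\to j'_*\mathbf 1$ is invertible modulo $\mathcal C_{d-1}$. The retraction factors this map as
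$$j_*\mathbf 1\to j_*j^*h_*\mathbf 1\to j'_*j'^*h_*\mathbf 1\to j'_*\mathbf 1.$$
Apply $i^*$ and proper base change to obtain Step 1.

*Step 2: for some $q'$-alteration $h:Y\to X$, the map $h^*\Psi_X\to\Psi_Y$ factors through $\mathcal C_{d-1}$.*

Call an object *elementary* if it lies in the thick subcategory generated by pushforwards of Thom spectra of virtual bundles on closed subschemes. Elementary objects are stable under every pullback. On a scheme with $\delta\le d-1$ they lie in $\mathcal C_{d-1}$, as one sees by trivializing the bundles on strata.

Suppose $X_\alpha$ and all strata of its normal crossings divisor $Z_{X_\alpha}$ are pure. Then $\Psi_{X_\alpha}$ is elementary. This follows from the triangle $\mathbf 1\to i^*j_*\mathbf 1\to\Sigma i^!\mathbf 1$, Mayer–Vietoris for the components of the divisor, and Lemma 2.2.

Apply condition (2) of admissibility $d$ times. We obtain a tower of $q'$-alterations
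$$Y=Y_d\to\dots\to Y_0=X$$
in which each base change map from $\Psi_{Y_{k-1}}$ to $\Psi_{Y_k}$ factors, Nisnevich locally, through an elementary object.

Pull these $d$ maps back to $Z_Y$. Since $\delta(Z_Y)\le d-1$, each is locally negligible with respect to $\mathcal C_{d-1}$. Their composite is $h^*\Psi_X\to\Psi_Y$, which is negligible by Lemma 5.2.

For this $h$, the map $\Psi_X\to h_*\Psi_Y$ is both zero and split injective modulo $\mathcal C_{d-1}$. Hence $\Psi_X\in\mathcal C_{d-1}$, proving $(*)$. ∎

## 6. Proofs of Theorems A and B

We return to $\mathcal D=\mathrm{SH}(-)_{(\ell)}$.

**Proposition 6.1.** *For $p\ne\ell$, every regular scheme $X$ of finite type over $\mathbb Z_{(p)}$ is pure.*

*Proof.* We may assume that $X$ is affine, integral and flat over $\mathbb Z_{(p)}$, of relative dimension $n$. Let $f$ be its structure map, and put $C=c_f(\mathbf 1)$. By Proposition 3.1 and Lemma 2.2, we must show that $C=0$.

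The generic fibre is smooth, so $C$ is supported in characteristic $p$. By Corollary 4.3 and Proposition 5.3, $C$ is compact. By Lemma 2.1(3) applied to the stalks of $C$, and by (P3), it suffices to prove that $c_f(H)=0$.

Choose a projective $\ell'$-alteration $h:Y\to X$ with $Y$ pure, using (G2). We work in $H$-modules, where the orientation identifies Thom twists with Tate twists. Purity for $f$ and for $h$ then gives maps
$$u:H\to\omega:=\Sigma^{-2n,-n}f^!H,\qquad \mathfrak p:h^*\to h^!.$$
We must show that $u$ is invertible. The map
$$w=h^!u\circ\mathfrak p(H)=\mathfrak p(\omega)\circ h^*u:\ h^*H\to h^!\omega$$
is the purity map for $fh$. It is invertible because $Y$ is pure.

For an $H$-module $F$, let $\tau_F$ be the composite
$$F\to h_*h^*F\xrightarrow{\mathfrak p}h_*h^!F\to F.$$
By the projection formula, $\tau_F$ is multiplication by $\tau_H\in H^{0,0}(X)$.

At a geometric generic point, $h$ is a trivial covering, so $\tau_H$ has the value $\deg h$ there. It has the same value at every point, because $H^{0,0}$ is $\mathbb Z_{(\ell)}$ on fields and on discrete valuation rings. This value is a unit. By (S3), every $\tau_F$ is invertible.

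Define $v$ as the composite
$$\omega\to h_*h^*\omega\xrightarrow{\mathfrak p}h_*h^!\omega\xrightarrow{w^{-1}}h_*h^*H\xrightarrow{\mathfrak p}h_*h^!H\to H.$$
The two expressions for $w$ give $vu=\tau_H$ and $uv=\tau_\omega$. So $u$ is invertible. ∎

**Proposition 6.2.** *Every excellent regular local ring $R$ in which $\ell$ is invertible is pure.*

*Proof.* By (P4) we may assume that $R$ has mixed characteristic $(0,p)$. The map $R\to\widehat R$ is regular, hence ind-smooth by Popescu's theorem. So $C(R)=C(\widehat R)$ by (P2), and we may assume that $R$ is complete.

By Cohen's structure theorem,
$$R=P/(g),\qquad P=W[[x_1,\dots,x_n]],\qquad g=p-\sum b_jx_j,$$
where $W$ is a Cohen ring, $b_j\in P$, and the $x_j$ map to a regular system of parameters of $R$.

The map $\mathbb Z_{(p)}[x_1,\dots,x_n]\to P$ is regular. By Popescu's theorem, $P$ is a filtered colimit of smooth $\mathbb Z_{(p)}[x]$-algebras $P_\alpha$. We may assume that the $b_j$ are defined compatibly in every $P_\alpha$. Put $R_\alpha=P_\alpha/(g)$, so that $R=\operatorname{colim}R_\alpha$.

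The ideal $(g,x)=(p,x)$ of $P_\alpha$ defines a regular subscheme of codimension $n+1$. Hence $R_\alpha$ is regular in a neighbourhood of $Z_\alpha=\{x=0\}$, and the $x_j$ form a regular sequence there. By Proposition 6.1 and Lemma 2.2, the purity map for $Z_\alpha\subset\operatorname{Spec}R_\alpha$ is an equivalence.

These closed immersions form a cartesian, Tor-independent system whose limit is the closed point of $R$. Their purity maps are compatible, so (S2) gives $C(R)=0$. ∎

*Proof of Theorem A.* Let $C$ be the cofibre of the purity map in $\mathrm{SH}(Z)_\Lambda$, and let $x\in Z$. For each prime $\ell$ different from the characteristic of $\kappa(x)$, the rings $\mathcal O_{X,x}$ and $\mathcal O_{Z,x}$ are pure by Proposition 6.2. So $(x^!C)_{(\ell)}=0$ by Lemma 2.2. The characteristic of $\kappa(x)$, if positive, is invertible in $\Lambda$. Hence $x^!C=0$, and (S3) gives $C=0$. ∎

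*Proof of Theorem B.* Every regular quasi-excellent $\mathbb Z[1/\ell]$-scheme is pure, by Proposition 6.2. Together with (G1), this shows that every quasi-excellent $\mathbb Z[1/\ell]$-scheme is admissible. Apply Proposition 5.3. ∎

## 7. Proof of Theorem C

We use the conventions of §5, with $S$ regular. For $f:X\to S$ put $\omega_X=f^!\mathbf 1$. Let
$$\Delta(F)=\operatorname{cofib}(F\to D_XD_XF).$$
This exact functor commutes with proper pushforward. We prove by induction on $d$ that it vanishes on $\mathcal C_d$. It suffices to show that $\Delta_X:=\Delta(\mathbf 1_X)$ vanishes when $X$ is integral and $\delta(X)=d$.

Put $\mathcal E_X=\underline{\mathrm{Hom}}(\omega_X,\omega_X)$. Then $\Delta_X$ is the cofibre of the unit $\mathbf 1\to\mathcal E_X$. If $X$ is regular, $\omega_X$ is invertible by Proposition 6.2 and Lemma 2.2, so this unit is an equivalence.

For any $g:Y\to X$, applying $D_X$ to the counit $g_!\omega_Y\to\omega_X$ gives a map $\mathcal E_X\to g_*\mathcal E_Y$. Let
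$$\phi_g:g^*\mathcal E_X\to\mathcal E_Y$$
be its adjoint. The maps $\phi_g$ are transitive and preserve units, and they are equivalences for étale $g$. For proper $g$, the map $\mathcal E_X\to g_*\mathcal E_Y$ is the double dual of $\mathbf 1\to g_*\mathbf 1$. It then induces a map $\psi_g:g^*\Delta_X\to\Delta_Y$ on cofibres.

*Step 1: for a $q'$-alteration $h:Y\to X$, the adjoint $\Delta_X\to h_*\Delta_Y$ of $\psi_h$ is split injective.*

This adjoint is obtained by applying $\Delta$ to $\mathbf 1\to h_*\mathbf 1$. Let $j$ be a dense open immersion as in Lemma 5.1. The cofibres of $j_!\mathbf 1\to\mathbf 1$ and of $j_!j^*h_*\mathbf 1\to h_*\mathbf 1$ lie in $\mathcal C_{d-1}$. By induction, our map is therefore $\Delta$ of the split injection $j_!\mathbf 1\to j_!j^*h_*\mathbf 1$.

*Step 2: if $h$ is as in (G1), then $\psi_h$ vanishes on each $Y_\alpha$.*

Let $g:X_\alpha\to X$ be the structure map. Since $\mathcal E_{X_\alpha}=\mathbf 1$, the restriction of $\phi_h$ to $Y_\alpha$ factors through the unit of $\mathcal E_{Y_\alpha}$. So on $Y_\alpha$ the composite $h^*\mathcal E_X\to h^*\Delta_X\to\Delta_Y$ is zero. Hence $\psi_h$ factors there through the pullback of the boundary map $\Delta_X\to\Sigma\mathbf 1$.

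That boundary map already vanishes on $X_\alpha$, because $\phi_g$ is a retraction of $\mathbf 1\to g^*\mathcal E_X$. This proves Step 2.

Now take a tower of $d+1$ alterations as in (G1), with composite $h:Y\to X$. By Step 1, the composite map $\Delta_X\to h_*\Delta_Y$ is split injective. By Step 2, its adjoint is a composite of $d+1$ maps that vanish Nisnevich locally. This composite is zero by Lemma 5.2 with $e=-1$. Hence $\Delta_X=0$. ∎

Together with Theorem B, this shows that $D_X$ is an anti-equivalence on compact objects. It follows formally that it exchanges $g_!$ with $g_*$, and $g^*$ with $g^!$.

## 8. Consequences

*Proof of Corollary D.* Let $A$ be any cellular commutative ring spectrum in $\mathcal D(\mathbb Z[1/\ell])$. The functors $f_*$, $f^!$ and $\underline{\mathrm{Hom}}(F,-)$, for compact $F$, commute with colimits and with the $\Sigma^{a,b}$. They therefore commute with $A\otimes-$.

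So the free module functor commutes with the six operations on compact objects. Its image generates the compact $A$-modules as a thick subcategory. Theorems A–C for $A$-modules follow.

The spectra $H$, $\mathrm{MGL}$ and $\mathrm{KGL}$ are cellular. So is $\mathrm{kgl}_{(\ell)}$, because inverting its Bott element gives $\mathrm{KGL}_{(\ell)}$, and the cofibre of that element is $H$ [BEM]. ∎

*Proof of Corollary E.* We may assume that $X$ is connected. Choose a closed immersion $i:X\to P$ of codimension $c$, with $P$ smooth over $\mathbb Z$. The object $c_i(H\mathbb Z)[1/N]$ vanishes over $\mathbb Z[1/N]$ by (P1). Its costalks at the remaining points vanish by Corollary D. Hence
$$H\mathbb Z^{2n-m,n}(X)[1/N]\cong H\mathbb Z_X^{2n+2c-m,\,n+c}(P)[1/N].$$
On smooth $\mathbb Z$-schemes, $H\mathbb Z$ represents the Zariski hypercohomology of Bloch's cycle complex [Sp]. By Levine's localization theorem [Le], the right side is $\mathrm{CH}^n(X,m)[1/N]$, where higher Chow groups are defined by the same hypercohomology. ∎

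In particular, after inverting $N$, the multiplicative motivic spectral sequence of [BEM] converging to $K_*(X)$ has the higher Chow groups of $X$ as its $E_2$-term.

Finally, we record what the method gives at the residue characteristic. This uses the integral Hopkins–Morel theorem of Bachmann–Hopkins [BH], which was not used above.

**Proposition 8.1.** *Let $p$ be odd, and let $i:Z\to X$ be a closed immersion of regular schemes. Suppose that each of $X$ and $Z$ lies over a field or is monomial over a discrete valuation ring of mixed characteristic $(0,p)$. Then the purity map is an equivalence in $\mathrm{SH}(Z)$, with no prime inverted.*

*Proof.* By Lemma 2.2 and Proposition 4.2, it remains to show that monomial schemes are pure for $\ell=p$. Lemma 4.1 and Proposition 4.2 use the hypothesis $\ell\neq p$ only through Proposition 3.1. So it suffices to treat a discrete valuation ring $V$, with closed point $\iota$.

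Spitzweck [Sp] proves that $\Sigma^{2,1}\iota^!H\simeq H$. The purity map $H\to\Sigma^{2,1}\iota^!H$ is therefore a map of effective spectra, and its invertibility can be tested in weight zero. Over each field $k'$ as in §3, it sends $1$ to a unit multiple of $\partial[\pi]$. This class generates $H^{2,1}_{k'}(V')=\mathbb Z_{(p)}$. So $c_\iota(H)=0$.

By [BH], $H\mathbb Z$ is the quotient of $\mathrm{MGL}$ by the generators of the Lazard ring over any base, so it is cellular. Thus $H\otimes C(V)=0$. Step 1 of Proposition 3.1 does not use $\ell\ne p$, so $C(V)$ is bounded below. Parts (1) and (2) of Lemma 2.1 give $C(V)=0$. ∎

## References

- [Ay] J. Ayoub, *Les six opérations de Grothendieck et le formalisme des cycles évanescents dans le monde motivique*, Astérisque 314–315 (2007).
- [Ba1] T. Bachmann, *On the conservativity of the functor assigning to a motivic spectrum its motive*, Duke Math. J. 167 (2018).
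- [Ba2] T. Bachmann, *η-periodic motivic stable homotopy theory over Dedekind domains*, J. Topol. 15 (2022).
- [BD] M. Bondarko, F. Déglise, *Dimensional homotopy t-structures in motivic homotopy theory*, Adv. Math. 311 (2017).
- [BEM] T. Bachmann, E. Elmanto, M. Morrow, *$\mathbb A^1$-invariant motivic cohomology of schemes*, arXiv:2508.09915.
- [BH] T. Bachmann, M. J. Hopkins, *Motivic Eilenberg–Mac Lane spaces at the characteristic*, arXiv:2611.02320.
- [CD1] D.-C. Cisinski, F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.
- [CD2] D.-C. Cisinski, F. Déglise, *Étale motives*, Compos. Math. 152 (2016).
- [De] F. Déglise, *Orientation theory in arithmetic geometry*, in K-Theory: Proceedings of the International Colloquium, Mumbai, 2016.
- [DFJK] F. Déglise, J. Fasel, F. Jin, A. A. Khan, *On the rational motivic homotopy category*, J. Éc. polytech. Math. 8 (2021).
- [DJK] F. Déglise, F. Jin, A. A. Khan, *Fundamental classes in motivic homotopy theory*, J. Eur. Math. Soc. 23 (2021).
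- [EK] E. Elmanto, A. A. Khan, *Perfection in motivic homotopy theory*, Proc. Lond. Math. Soc. 120 (2020).
- [GP] G. Garkusha, I. Panin, *The triangulated category of K-motives $DK_-^{\rm eff}(k)$*, J. K-Theory 14 (2014).
- [GS] H. Gillet, C. Soulé, *Intersection theory using Adams operations*, Invent. Math. 90 (1987).
- [Ho1] M. Hoyois, *From algebraic cobordism to motivic cohomology*, J. reine angew. Math. 702 (2015).
- [Ho2] M. Hoyois, *A quadratic refinement of the Grothendieck–Lefschetz–Verdier trace formula*, Algebr. Geom. Topol. 14 (2014).
- [ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).
- [L] *Comparison of Lazard ring and diagonal of algebraic cobordism*, arXiv:2612.15456.
- [Le] M. Levine, *Techniques of localization in the theory of algebraic cycles*, J. Algebraic Geom. 10 (2001).
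- [Mo1] F. Morel, *The stable $\mathbb A^1$-connectivity theorems*, K-Theory 35 (2005).
- [Mo2] F. Morel, *$\mathbb A^1$-algebraic topology over a field*, Lecture Notes in Math. 2052, Springer, 2012.
- [Rö] O. Röndigs, *The zeroth stable homotopy groups of motivic spheres over the integers*, arXiv:2610.03069.
- [Sp] M. Spitzweck, *A commutative $\mathbb P^1$-spectrum representing motivic cohomology over Dedekind domains*, Mém. Soc. Math. Fr. 157 (2018).
- [SS] J. Schmidt, F. Strunk, *Stable $\mathbb A^1$-connectivity over Dedekind schemes*, Ann. K-Theory 3 (2018).
- [Z] B. Zhang, *Voevodsky's motives and zeroth slice of motivic sphere*, arXiv:2610.34898.
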